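# Sierksma's conjecture in the plane for a large number of parts

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *Tverberg partition* of a set of $3r-2$ points in the plane is a partition into $r$ parts whose convex hulls have a common point. Birch proved that one always exists. Sierksma conjectured in 1979 that there are always at least $((r-1)!)^2$ of them. We prove this conjecture for all sufficiently large $r$.

## 1. Introduction

A *Tverberg partition* of a set of $(d+1)(r-1)+1$ points in $\mathbb R^d$ is an unordered partition into $r$ parts whose convex hulls intersect. Its existence was proved by Birch [3] for $d=2$ and by Tverberg [14] in general. Let $T(r,d)$ be the least number of Tverberg partitions of such a set. Placing $r-1$ points near each vertex of a simplex and one at its centre shows that $T(r,d)\le((r-1)!)^d$. Sierksma [12] conjectured that equality holds, see [2]. Many other sets attain this value [16].

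Vučić and Živaljević [15] proved $T(r,d)\ge (r/2)^{(d+1)(r-1)/2}/(r-1)!$ for prime $r$. Bounds of this kind were obtained for prime powers by Hell [8], and for all $r$ by Blagojević and Blagojević [4]. Hell [9] also proved $T(r,d)\ge(r-d)!$. The conjectured value was established for $(r,d)=(3,2)$ by Hell [10], see also [13], and announced for $(3,3)$ by Na [11]. The title of the recent preprint [17] announces asymptotically sharp bounds; we could not consult its text and do not use it.

We determine the exact value in the plane for all but finitely many $r$.

**Theorem 1.** *There is an $r_0$ such that $T(r,2)=((r-1)!)^2$ for every $r\ge r_0$.*

The proof uses compactness and gives no explicit $r_0$.

Section 2 introduces three-colourings of a planar set and a topological lemma. In Section 3 we show that a counterexample must be very close to three clusters and one extra point, and then prove the exact bound for such sets.

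## 2. Preliminaries

Put $k=r-1$; asymptotic notation refers to $k\to\infty$. Let $X$ be a set of $3k+1$ points. A small perturbation creates no Tverberg partition, so we take the coordinates algebraically independent. A Tverberg partition then consists of triangles and either one singleton or two segments. The *weight* of a family of partitions is its size divided by $k!^2$. We identify a part with its convex hull.

### 2.1. Colourings

A *colouring* of a set has three classes $A,B,C$, of sizes between $0.99k$ and $1.01k$. It is *balanced* if the sizes are equal. The letters $i,j,l$ denote the three colours in some order, and $a,b,c$ denote points of $A,B,C$. A set is *rainbow* if it repeats no colour.

An *edge* is a directed segment $ab$, $bc$ or $ca$, and its *type* is the missing colour. It is *positive* at the points strictly to the left of its line and *negative* at those strictly to the right. Let $kL_i(x)$ be the number of edges of type $i$ that are not positive at $x$. Put $L=L_A+L_B+L_C$ and $Z_M=\{x:L(x)\le M\}$. The colouring is *ordered* at $x$ if every triple $a,b,c$ is seen from $x$ in counterclockwise order. Colours may be permuted freely, reflecting the plane if necessary.

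**Lemma 1.** *If $L(x)\le 1/10$, the colouring is ordered at $x$. If it is ordered at $x$, the following hold.*

1. *No point lies in two edges of different types that are both non-positive at $x$.*
2. *If the line of an edge of type $j$ passes through $x$, then $x$ is on the edge, and all points of colour $j$ are on its positive side.*
3. *If $ab$ is negative at $x$ and $a'b$ is not, then $aba'$ contains $x$. A ray from $x$ towards a point of $C$ leaves this triangle through $ab$.*
4. *A ray from $x$ towards a point of colour $j$ does not leave a rainbow triangle containing $x$ through its edge of type $j$.*

*Proof.* Take $a',b',c'$ lying in no non-positive edge. The rays from $x$ opposite to these points separate the classes. The four statements are read off the cyclic order. ∎

The next proof uses that a line cutting two separated sets is determined by how much it cuts off each, cf. [1].

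**Lemma 2.** *For $0<M\le\sqrt k$, only $O(Mk\log k)$ edges are non-positive somewhere in $Z_M$.*

*Proof.* Consider type $C$, and let $o$ be a centrepoint of $C$. Call $a$ (or $b$) *wrong* at $x$ if $oa$ (or $bo$) is not positive at $x$. A wrong point lies in at least $|C|/3$ non-positive edges, so $O(M)$ points are wrong at each $x\in Z_M$. The signs involved are those of linear functions of $x-o$, and a finitely generated planar cone is generated by four of its generators. Hence $O(M)$ points are wrong somewhere in $Z_M$. Delete them. Now every line $ox$ with $x\in Z_M$ separates $A$ from $B$.

Let $ab$ be non-positive at $x\in Z_M$, and let its closed positive side contain $s$ points of $A$ and $t$ points of $B$. The $st$ edges between these points cross $ox$ on that side, so they are non-positive at $x$. Thus $st\le Mk$. The positive sides of two distinct edges are strictly nested on one side of a separating line, so $(s,t)$ determines the edge. ∎

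A *sample* $\omega$ of a balanced colouring is a partition into rainbow triangles; random samples are uniform. The vertices of a triangle are *partners*, and each is the *apex* of the opposite side. Let $K(\omega)$ be the set where no edge of $\omega$ is negative. If nonempty, it is a two-dimensional polygon equal to the intersection of the triangles.

The number $S$ of edges of a fixed type and from a fixed set that occur in a random sample satisfies [7, Proposition 1.1]
$$\Pr(|S-\mathbb ES|\ge t)\le 2\exp\big(-t^2/(4\mathbb ES+2t)\big).\tag{1}$$

**Lemma 3.** *Let the classes have size $n$, and let $F$ be a set of edges of maximum degree $\Delta\le n/8$. A random sample avoids $F$ with probability at least $(1-1/(n-4\Delta))^{|F|}$.*

*Proof.* Suppose a sample avoids $F'\subset F$ and contains $ab\in F$. In at least $n-4\Delta-1$ ways, exchanging $a$ with another point of $A$ gives a sample avoiding $F'$ and $ab$. The result determines the original. Add the edges of $F$ one at a time. ∎

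### 2.2. Reference triangles

Suppose that a colouring $\chi_0$ of $X$ has classes of size $k+o(k)$, and that $L(x_0)=o(k)$ for some generic point $x_0$. Choose a generic point $o_i$ near a centrepoint of class $i$, and give it colour $i$. Every closed halfplane containing $o_i$ contains at least $0.33k$ points of that class. Hence:

$(\star)$ *If the edge between $u$ and $o_i$ is non-positive at $x$, then so are at least $0.33k$ edges at $u$.*

Two applications show that $x_0$ is inside the triangle $o_Ao_Bo_C$. Let $\lambda_i$ be its barycentric coordinates. For generic $x$ inside it, let $\chi_x$ give $u$ the colour $i$ maximizing $\lambda_i(u)/\lambda_i(x)$; equivalently, $uo_jo_l$ contains $x$. This colouring is ordered at $x$. By $(\star)$, $\chi_{x_0}$ differs from $\chi_0$ in $o(k)$ points.

We only consider points $x$ for which $\chi_x$ differs from $\chi_0$ in at most $k/1000$ points. Then every point lies in at most $0.68k$ edges of $\chi_x$ negative at $x$. Let $k+m_i(x)$ be the class sizes of $\chi_x$, and write $\Lambda_i(x),\Lambda(x)$ for $L_i(x),L(x)$ computed with $\chi_x$.

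Fix a base point $w$, and let $s(x)$ be the number of points where $\chi_x$ and $\chi_w$ differ. A colour $i$ is *leading* at $x$ if it maximizes $\lambda_i(x)/\lambda_i(w)$.

**Lemma 4.** *Let $i$ be leading at $x$, and let $d$ points have colour $i$ in $\chi_w$ but not in $\chi_x$. Then*
$$m_i(x)=m_i(w)-d,\qquad \max_j\,(m_j(x)-m_j(w))\ge s(x)-d,\qquad \Lambda_i(x)\le\Lambda_i(w)+0.68d .$$
*Moreover, if $\chi_x$ and $\chi_w$ have the same class sizes on a subset of $X$, they agree on it.*

*Proof.* A point can only move to a colour with a smaller ratio $\lambda(x)/\lambda(w)$. This gives everything except the bound on $\Lambda_i$.

Say $i=A$, and let $bc$ be an edge of $\chi_x$ negative at $x$. By Lemma 1(3), $o_B$ and $o_C$ are on its negative side. So is $w$, which lies in $xo_Bo_C$. Also $b$ precedes $o_B$ around $x$, that is, $\lambda_A(b)/\lambda_A(x)\ge\lambda_C(b)/\lambda_C(x)$. Hence $\chi_w(b)\ne C$, and likewise $\chi_w(c)\ne B$. So $bc$ is an edge of $\chi_w$ negative at $w$, or one of its ends is among the $d$ points. ∎

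Consider the cells cut out by the lines spanned by $X$ and the $o_i$. The quantities $s,m,\Lambda_i$ differ by $O(1)$ between touching cells. The *label* of a vector $z$ with coordinate sum $1$ is an index of a largest coordinate. A tie between two indices is resolved by the rule that $A$ beats $B$, $B$ beats $C$, and $C$ beats $A$.

**Lemma 5.** *Let $\theta\le1$ and $M\le k/2000$, with $1+\Lambda(w)+|m(w)|=o(\theta M)$. Let $\Omega$ be the union of the closed cells on which $s+\Lambda\le M$. Suppose each cell of $\Omega$ carries a vector $z$ with sum $1$ such that, for all $i$,*
$$z_i\le m_i+1.1\Lambda_i-\tfrac\theta2(\Lambda_j+\Lambda_l)+o(\theta M),\qquad |z_i-m_i|\le4\Lambda+o(M).$$
*Then some point lies in cells of $\Omega$ with all three labels.*

*Proof.* Let $x$ be a boundary point of $\Omega$ and let $i$ be leading at $x$. In the cells at $x$ we have $s+\Lambda=M+O(1)$, and Lemma 4 gives $z_i\le-\theta\Lambda/3+o(\theta M)$. If $\Lambda\ge M/100$, then $z_i<0$. Otherwise $\max_jz_j-z_i\ge s-8\Lambda-o(M)>0$. So the label $i$ does not occur at $x$.

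Label the rest of the reference triangle by an index minimizing $\lambda_i(x)/\lambda_i(w)$. The side opposite $o_i$ then has label $i$, so by Sperner's lemma the closures of the three label classes meet. They cannot meet outside $\Omega$ or on its boundary. ∎

## 3. Proof of the main result

In Propositions 1–3, $X$ ranges over a sequence of sets with $k\to\infty$ whose Tverberg partitions have weight less than $1$. We pass to subsequences freely. Put $\delta=(\log k)^{-200}$.

**Proposition 1.** *There are $\chi_0$ and $x_0$ as in Section 2.2.*

**Proposition 2.** *There is a point $w$ with $\Lambda(w)+|m(w)|=O(\log k)$.*

**Proposition 3.** *There are $p\in X$ and a balanced colouring of $X\setminus\{p\}$ such that the segment $pc$ meets $Z_\delta$ for all but $2\delta k$ points $c\in C$.*

**Proposition 4.** *If $k$ is large and $X$ satisfies the conclusion of Proposition 3, its Tverberg partitions have weight at least $1$.*

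*Proof of Theorem 1.* The upper bound is Sierksma's example. If the lower bound failed for infinitely many $r$, Propositions 3 and 4 would contradict each other. ∎

### 3.1. Three clusters

*Proof of Proposition 1.* For generic $x$, turn a directed line about $x$ through a half-turn, starting from the vertical. Give the points of $X$, as they are met, consecutive intervals of length $3/|X|$ in $[0,3]$, translated by $3$ for the points met behind $x$. Lebesgue measure on these intervals is a measure of mass $3$ on $\mathbb R/6\mathbb Z$, the *profile* of $x$. A *limit profile* is a weak limit of profiles as $k\to\infty$. Write $-I$ for the arc antipodal to $I$.

A triple is *surrounding* if it lies in no semicircle. Let $\mu^{(3)}$ be the restriction of $\mu^3/6$ to surrounding triples, and let $n(\mu)$ be its mass. A *coupling* of $\mu$ is a probability measure $g\mu^{(3)}$, with $g$ bounded and symmetric, whose three marginals sum to $\mu$. Its *entropy* is $H=-\int g\log g\,d\mu^{(3)}$.

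*Step 1: a limit profile giving every semicircle mass greater than $1$ has no coupling with $H>0$.*

Take $X$ and $x$ with profile close to $\mu$. Choose a vertex of the cell of $x$ in the arrangement of segments spanned by $X$, and delete the one or four points defining it. Every partition of the rest into triangles containing $x$ yields a Tverberg partition.

Cut the circle into $2q$ equal arcs. For each triple $\tau$ of arcs all of whose transversals are surrounding, form $\lfloor(1-\eta)k\int_\tau g\,d\mu^{(3)}\rfloor$ disjoint triangles. If $q$ is large compared with $1/\eta$, the $3t\approx3\eta k$ remaining points have at least $(1+\varepsilon)t$ points in each halfplane at $x$, where $\varepsilon=\varepsilon(\mu)>0$. Cut their cyclic order into $3u$ nearly equal blocks, periodically with period $u=\lceil 3/\varepsilon\rceil$. As in [3], any points from blocks $v,v+u,v+2u$ surround $x$. This gives $t!^2e^{-O(t)}$ completions.

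Each partition is obtained at most $\binom kt$ times. By Stirling's formula and Jensen's inequality, we obtain at least $k!^2e^{kH/2}$ partitions if $\eta$ is small and $q$ is large. This contradicts the choice of $X$.

*Step 2: a coupling of entropy zero.*

Let a measure $\mu'$ give mass $1$ to each of three arcs $I_A,I_B,I_C$ of length at most $3$ that partition the circle counterclockwise. Let $\ell_i$ be the $\mu'^2$-mass of the negative edges of type $i$, and put
$$F_{ij}=\ell_i\,\mu'(I_i\cap-I_j),\qquad \Phi_j=\sum_iF_{ij}-\ell_j .$$
Then $\sum_jF_{ij}=\ell_i$ and $\sum_j\Phi_j=0$.

Suppose $\Phi=0$. Put $g=1$ on rainbow triples without negative edges. Put $g=\ell_i/\ell_j$ on triples formed by a negative edge of type $j$ and a point of $I_i\cap-I_j$, and $g=0$ elsewhere. These are the surrounding triples used by Bukh [6]. The equation $\Phi=0$ says that $g$ is a coupling of $\mu'$. Its entropy is $-\sum F_{ij}\log(\ell_i/\ell_j)=0$.

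*Step 3: finding the arcs.*

Fix a small $\gamma>0$. For a profile $\mu$, subtract $\gamma$ times the sum of the marginals of $\mu^{(3)}$, and normalize to mass $3$. Call the result $\mu'$. Temporarily add a tiny multiple $\zeta$ of Lebesgue measure to $\mu'$ and renormalize. Cut the circle into three arcs of mass $1$, starting at $0$. Label $x$ by $j$ if $I_j$ has length at least $3$. If there is no such arc, label it by some $j$ with $\Phi_j\ge0$.

For $x$ far away, $\mu$ vanishes on a semicircle. The label is then the index of an arc meeting this semicircle: if no arc has length at least $3$, the arc missing it has $\Phi_j=-1+O(\zeta)$. As $x$ goes around a large circle, the semicircle turns once. By Sperner's lemma, three touching cells have different labels.

Let $k\to\infty$ and then $\zeta\to0$. Note that an arc of length exactly $3$ has $\ell_j=0$, hence $\Phi_j\ge0$. We obtain a limit profile $\mu$, and arcs with $\Phi=0$ for $\mu'$.

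*Step 4: conclusion.*

Write $n=n(\mu)$. Adding $\gamma\mu^{(3)}$ to $1-\gamma n$ times the coupling of Step 2 gives a coupling of $\mu$. Since $d\mu'/d\mu=1+O(\gamma)$, concavity shows that its entropy is at least $\gamma n\log n-O(\gamma^2)$.

If a semicircle has mass $h$, the triples with exactly one point in it have $\mu^{(3)}$-mass at most $h(3-h)^2/4\le1$. The coupling therefore shows $h\ge1+\gamma(n-1)$. By Step 1, $n\le1+O(\gamma)$.

Letting $\gamma\to0$, we get a limit profile with $n\le1$, and arcs with $\Phi=0$ for $\mu$ itself. Every coupling has entropy at most $\log n$, with equality only for constant density. So the function $g$ of Step 2 equals $1$ almost everywhere.

If all $\ell_i$ vanish, the arcs give the required colouring. Suppose $\ell_j>0$. Then $\ell_i=\ell_j$ whenever $\mu(I_i\cap-I_j)>0$, so $\mu(-I_j)=1$. The ends of negative edges of type $j$ lie in $I_i\cap-I_l$ and $I_l\cap-I_i$, so these two arcs have positive mass. It follows that the three $\ell$'s are equal and that $-I_A,-I_B,-I_C$ have mass $1$.

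The union of the two arcs just named carries almost no surrounding triple, since $g$ vanishes there. A positive and a negative edge between them would together contain one. Hence almost all edges between them are negative. Only reversals of these edges could be negative of type $j$ for the colouring $-I_A,-I_B,-I_C$. This colouring is therefore as required. ∎

*Proof of Proposition 2.* Fix a small constant $\gamma$. Apply Lemma 5 with base point $x_0$, $M=\gamma^3k$, $\theta=1$ and $z_i=m_i+\Lambda_i-(\Lambda_j+\Lambda_l)/2$. It gives a generic point $x$ with $z=O(1)$ and $\Lambda\le\gamma^3k$. It suffices to show $\Lambda=O(\log k)$, so assume $\Lambda\to\infty$. Delete at most four points as in Step 1. We count partitions of the rest into triangles containing $x$.

Call a point *heavy* if it lies in $\eta k\ge\gamma k$ negative edges; these all have one type. There are at most $2\Lambda/\gamma\le2\gamma^2k$ heavy points, spanning $O(\gamma\Lambda k)$ edges. Attach independent coins to the heavy points, with success probability $\eta$, and to the negative edges without heavy ends, with probability $1/k$. Sorted by kind and type, the coins form six families.

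In a family with mean $\mu$, some number $t$ of successes with $|t-\mu|\le2\sqrt\mu$ has probability $P(t)\ge k^{-O(1)}$. Also
$$(\mu-0.68t)P(t)\le(t+1)P(t+1)\le4\mu P(t).$$
So in the family of largest mean we may shift $t$ by $O(\gamma\Lambda)$ at the cost of a factor $e^{-O(\gamma\Lambda)}$.

Each success will give a negative edge, completed as in Lemma 1(3) by a point of the colour of one of its ends. Use each of the two colours for half of the successes of each family. Since $z=O(1)$, changing the two numbers of the largest family by $O(\gamma\Lambda)$ leaves equally many unused points of each colour.

Now choose greedily, adding only unused points that are not heavy.

- A fraction $e^{-O(\gamma\Lambda)}$ of the sets of successful edges are matchings.
- A successful heavy point has $(1-O(\gamma))\eta k$ choices of a negative edge.
- An edge has $(1-O(\gamma))k$ completions in one colour and at least $0.31k$ in the other. By the inequality of means, the assignments of colours in a family contribute at least $(2\sqrt{0.31}\,k)^te^{-O(\gamma\Lambda)}k^{-O(1)}$.
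- An unsuccessful heavy point has $(1-\eta)(1-O(\gamma^2))k^2$ rainbow triangles containing $x$.
- Lemma 3 applies to the remaining points, with $\Delta=\gamma k$.

Up to the stated errors and the factors $2\sqrt{0.31}>1.1$, these counts are the probabilities of the coins times $k^2$ per chosen triangle. The total weight is thus at least $1.1^\Lambda e^{-O(\gamma\Lambda)}k^{-O(1)}$. It is less than $1$, so $\Lambda=O(\log k)$. ∎

### 3.2. The extra point

Let $\theta=(\log k)^{-\kappa}$ for a large constant $\kappa$, and put $M=\theta^{-3}$ and $D=M^3$. Let $Z=Z_{M^2}$ for the colouring $\chi_w$. Call an edge *relevant* if it is non-positive somewhere in $Z$. There are at most $Dk$ of them.

The points in at least $k/D^2$ relevant edges are *hubs*. Declare a few more points hubs so that each class has $k-h$ other, *ordinary*, points. There are then $3h+1$ hubs, with $h=O(D^3)$. We regard hubs as uncoloured. By $(\star)$, $Z$ lies inside the reference triangle and ordinary points keep their colours in $\chi_x$ for $x\in Z$. So they are ordered throughout $Z$, and none lies in $Z$. A relevant edge with ordinary ends is *light*.

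A *pattern* $\Pi$ at $y\in Z$ is a family of disjoint parts containing $y$ such that:

- the parts are triangles, except for one singleton or two segments;
- every hub is in a part whose other points are ordinary;
- every other part is a light edge, or a light edge negative at $y$ together with an ordinary point of the colour of one of its ends;
- equally many ordinary points of each colour are unused.

A pattern is *lean* if a triangle, or the union of its two segments, has two ordinary points of the same colour. Otherwise it is *plain*.

If $\ell k$ light edges are negative at $y$, put $\mathrm w(\Pi)=k^{2-2|\Pi|}e^{-\ell}$. By Lemma 3, the completions of $\Pi$ by rainbow triangles containing $y$ have weight at least $(1-O(\theta))\mathrm w(\Pi)$. Different patterns have different completions, so
$$\sum_\Pi\mathrm w(\Pi)\le1+O(\theta).\tag2$$

A *transversal* is a rainbow triple of ordinary points. Define a random configuration $\xi$ as follows. Select each light edge independently with probability $1/k$, and give every light edge and every hub an independent uniform transversal. With probability $1-O(1/D)$, the following hold for the hubs and selected edges:

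- all points involved are distinct;
- no relevant edge joins two transversal points;
- no relevant edge joins a selected edge to its own transversal.

We assume this, and ignore additional edges that would violate it; their expected number is $O(k/D)$. Seen from a point of $Z$, the transversal points and their antipodes then occupy six disjoint arcs $A,-C,B,-A,C,-B$.

At $x\in Z$, a hub can replace exactly one point of a transversal so that the triangle still contains $x$. The colour of that point is its *class*. The *ambiguity* $\alpha(\Pi)$ is a sum over the hubs in triangles with two different colours. Each contributes the probability that a fresh transversal gives it a class other than the missing colour.

We say that $\xi$ *supports* $\Pi$ if hubs and light edges use only points of their own transversals, light segments are selected, and the negative light edges used are exactly the selected ones. This has probability at most $(1+O(\theta))\mathrm w(\Pi)$.

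**Lemma 6.** *The sum of $\mathrm w$ over lean patterns is $O(\theta)$. For $10\le t\le1/\theta$, its sum over plain patterns with $\alpha>t$ is $O(1/t)$. With probability $1-O(\theta)$, $\xi$ supports exactly one plain pattern.*

*Proof.* Let $\theta\le\vartheta\le0.1$. Give each hub a second transversal with probability $\vartheta$. Let each light edge *prefer* the colour of one of its ends, chosen at random. At generic $x\in Z$ form these triangles.

- A selected negative edge takes the point of the preferred colour from its transversal.
- A hub replaces a point of its first transversal, unless its two transversals give different classes $i,j$. In that case it takes their two points of colour $l$, and this triangle contains $x$.

Let $\mathbf e_i$ be the unit vectors and $\mathbf 1$ their sum. The *state* of a part is $\mathbf 1$ minus the vector counting its ordinary points by colour. Let $z$ be the sum of the states minus $h\mathbf 1$. Its coordinates sum to $1$.

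We compare $z$ with $m(x)$. A selected negative edge of type $j$ contributes $\mathbf e_j-\mathbf e_i$ or $\mathbf e_j-\mathbf e_l$ to $z-m$, with equal probability. Let a hub have colour $i$ in $\chi_x$, and negative edges of type $j$ to a fraction $\eta$ of the ordinary points of colour $l$. It contributes $\mathbf e_j-\mathbf e_i$ with probability $(1-\vartheta)\eta+\vartheta\eta^2$, and $\mathbf e_j-\mathbf e_l$ with probability $2\vartheta\eta(1-\eta)$. By Bernstein's inequality, with probability $1-O(1/k)$ we have $|z-\mathbb Ez|=O(\sqrt{M\log k})$ on all cells of $\Omega\subset Z$. So Lemma 5 applies and gives a point $y$ with all three labels.

For each triangle that changes at $y$, use instead the segment or hub through $y$. Its state dominates the states in all cells around $y$. The resulting vector $\hat z$ therefore satisfies $\hat z\ge\mathbf 1$. Its sum is at most $3$, so $\hat z=\mathbf 1$, and we have a pattern.

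A given plain pattern arises with probability at most $(1+O(\vartheta))e^{-\vartheta\alpha}\mathrm w$. A given lean pattern arises with probability at most $(3/4+O(\vartheta))\mathrm w$. Indeed, a triangle with a repeated colour costs a factor $1/2$ or $2\vartheta$. Suppose instead that both segments have an ordinary end of colour $C$. With probability at least $1/4-O(\vartheta)$, no hub on them has a second transversal and no light one prefers $C$. Then $z_C=1$ in all cells around $y$, so the label $A$ is missing.

Hence
$$1-O(\vartheta)\le\sum_{\text{plain}}e^{-\vartheta\alpha}\mathrm w+\tfrac34\sum_{\text{lean}}\mathrm w .$$
Comparing with (2) for $\vartheta=\theta$ and $\vartheta=1/t$ gives the first two claims. For $\vartheta=\theta$, the pattern found is plain and supported by $\xi$ with probability $1-O(\theta)$. Uniqueness follows from (2). ∎

Let $v$ be a hub and $q$ an ordinary point. Call the segment $vq$ *$\varepsilon$-good* if it meets $Z_\varepsilon$ for some balanced colouring of $X\setminus\{v\}$ extending the ordinary colours.

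**Lemma 7.** *There is an absolute constant $c_0>0$ such that, for $\varepsilon=\theta^{c_0}$, the following holds with probability $1-\varepsilon$. Either the plain pattern of $\xi$ has an $\varepsilon$-good segment, or it has a singleton $v$ for which $vq$ is $\varepsilon$-good for all but $\varepsilon k$ points $q$ of some colour.*

*Proof.* Let $x$ be the point of the pattern. After renaming colours, its segments are $vc$ and $ab$, where $v$ is a hub, $c$ is ordinary, and at most one of $a,b$ is a hub. In the singleton case, let $c$ be any point of the transversal of $v$. Give each other hub the colour missing from its triangle or from the edge $ab$. This defines a balanced colouring $\chi$ of $X\setminus\{v\}$, to which $L$ now refers. Write $L_i^\circ$ for $L_i(x)$ without the edges at the hubs of the segments.

Call a random variable *negligible* if its minimum with $1$ has expectation at most a fixed positive power of $\theta$. By Lemma 6 we may assume $\alpha\le t$ at a cost $O(1/t)$. In each claim below we take for $t$ a sufficiently small positive power of $1/\theta$.

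We use two observations. First, up to an error $O(\theta)$, we may sum over all supported plain patterns. Given $x$, the segments and $\chi$, the other hubs and the light edges not negative at $x$ then behave independently. So, with probability $1-O(1/k)$, as long as at most two hub triangles or selected edges become invalid along $vc$, the value of $L$ grows by at most $\log^2k$. The motions below therefore stay in $Z$ and keep ambiguity $O(t)$.

Second, let an edge $e$ be negative at a point where the triangle of its hub, if it has one, is valid. It can be *completed by* the colour $i$ of either end, using its own transversal or that of its hub. This adds $\mathbf e_{\mathrm{type}(e)}-\mathbf e_i$ to $z$. The triangle has a repeated ordinary colour unless the end of colour $i$ is a hub; we call that case a *flip*.

Suppose that each of $\beta k$ edges $e$ gives a lean pattern supported by $\xi$ except for its use of $e$. Then $\mathbb E\beta=O(t\theta)$. To see this, fix the pattern. There are $O(1)$ candidates for $e$ other than flips, and the probabilities that the other hubs have been flipped sum to at most the ambiguity. The same bound holds for $\beta k^2$ pairs of edges, at most one of which is a flip.

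*Claim 1: if there are two segments and $a$ is ordinary, then $L_B^\circ$ is negligible.*

Let $e$ be negative of type $B$. If both $b$ and the $C$-end of $e$ are hubs, exchange the roles of $A$ and $C$ and of the two segments. We may thus assume that $ab$ is light or that the $C$-end of $e$ is ordinary.

Complete $ab$ by $B$ and $e$ by $C$, so that $\hat z=\mathbf 1-\mathbf e_C$. Move towards $v$ until we reach $v$, leave a triangle, or meet a selected edge. A triangle made of a hub and transversal points $a',b'$ is never left, since we move towards its irrelevant side. Hence, by the six arcs, the other completion of $e$ and the original triangle of its hub stay valid.

If we reach $v$, or a side opposite a point of colour $C$, or a selected edge of type $C$, we have a pattern. Our assumption makes it lean. If that colour is $A$, complete $e$ by $A$ instead. If it is $B$, discard $e$. In these two cases we again have a pattern, and both of its segments have an ordinary end in $C$. In the last case $\xi$ itself supports a lean pattern. The second observation now proves the claim.

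Next move from $x$ towards $c$, giving the hub of $ab$, if any, its rainbow triangle. Let $y$ be the first point where we leave a hub triangle or meet a selected edge, and let $g$ be the edge met there.

*Claim 2: $L_C(y)$ is negligible.*

Since $c$ is on its negative side, $g$ does not have type $C$. Say it has type $A$. Completing by $A$ an edge $e$ of type $C$ negative at $y$ gives a pattern. It is lean unless the $A$-end $u$ of $e$ and the $C$-end of $g$ are both hubs.

In that case, make the other end of $e$ the $B$-point of the transversal of $u$. The new configuration supports a plain pattern at $y$, in which the edge from the former $B$-point to $u$ is negative of type $A$. This exchange preserves the measure. So the mirror image of Claim 1 bounds the expected number of these edges, with a loss $O(t)$.

*Claim 3: $\min(L_A^\circ,L_C^\circ)$ is negligible.*

Take negative edges $e,f$ of types $C,A$, and complete them by $A,C$ respectively. The resulting pattern at $x$ is lean unless both are flips. In that case $c$ is on the negative side of $f$, so $f$ is negative on all of $xy$. By Claim 2, all but negligibly many $e$ cross $xy$. For such an $e$, the exchange just used gives a plain pattern with segments $vc$ and $e$ at which all these $f$ are negative. The mirror image of Claim 1 applies again.

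By Claims 1 and 3 and their symmetric forms, we can choose the names of the colours, and the segment $vc$, so that $L_A(x)+L_B(x)$ is negligible. In the singleton case this choice does not depend on the transversal of $v$.

Let $\beta$ be a small positive power of $\theta$, and let $x'$ be the first point of $xc$ with $L_C(x')\le\beta$. If $x'$ does not exist, or if $\beta k$ new edges are negative there, then $L_C(y)>\beta$ with conditional probability $\Omega(\beta)$. By Claim 2 this situation has negligible probability. Otherwise $L(x')\le2\beta+L_A(x)+L_B(x)+O(1/k)$. Markov's inequality finishes the proof. ∎

*Proof of Proposition 3.* Choose $\kappa$ so that $\varepsilon\le\delta^{20}$, and say *good* for $\varepsilon$-good. By $(\star)$, a colouring witnessing that $vq$ is good is the restriction of some $\chi_x$. By Lemma 4 it depends only on $v$, and it differs from $\chi_w$ in $O(\log k)$ points.

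Suppose the proposition fails. Then for each hub $v$ and each colour, the segment from $v$ to the point of that colour in its transversal is good with probability at most $1-\delta$. By Lemma 7, with probability $1-\varepsilon$ the plain pattern has two segments, one of which is good.

Call a good segment $vc$ *strong* if its line separates $A$ from $B$, and similarly for the other colours. If it is not strong, then by the cyclic order at most $\varepsilon k$ points of $C$ lie on one side of it. We can then colour $v$ so that $vc$ is an edge meeting $Z_{4\varepsilon}$. By $(\star)$ and Lemma 4, only three colourings of $X$ arise in this way. By Lemma 2 there are $O(\varepsilon k\log k)$ such segments. So the probability that no hub has a strong segment to its transversal is $O(\varepsilon\log k)$.

These events, one for each hub and colour, are independent and have probability at most $1-\delta$. We can therefore form three disjoint groups of them such that, in each group, the probability that none occurs is between $\delta^2$ and $\delta$. With probability $1-3\delta$ each group has a first strong segment.

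Given such a segment, with probability $1-O(\varepsilon/\delta^2)$ all other hubs have valid rainbow triangles at its point of $Z_\varepsilon$, and no selected edge is negative there. Move from that point towards the hub. By the separation, we reach the hub or an edge joining the two separated classes. This is a supported plain pattern. So, with probability $1-o(1)$, the unique plain pattern has three different segments, which is absurd. ∎

### 3.3. The exact count

We now use the point $p$ and the colouring of Proposition 3, leaving $p$ uncoloured. Fix a generic $x_0\in Z_\delta$. Put $N=\log^4k$, and redefine $Z=Z_{\log^2k}$ and *relevant* accordingly.

A sample is *regular* if it has at most $N$ relevant edges, and every point at which at most $50$ of its edges are non-positive lies in $Z$. By Lemma 2 and (1), a random sample is regular with probability $1-O(k^{-10})$.

Let $\pi\le\delta$ be the probability that $K(\omega)=\emptyset$. By Helly's theorem, $\pi=0$ or $\pi\ge k^{-3}$. Call a Tverberg partition *rainbow* if all its parts are, and let $\nu$ be the weight of the others. The next lemma is a planar relative of the degree count in [5].

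**Lemma 8.** *The rainbow Tverberg partitions have weight at least $1-(1+o(1))\pi$.*

*Proof.* Let $K=K(\omega)\ne\emptyset$. A corner of $K$ where edges $e,e'$ with apices $q,q'$ cross is *reflex* if $qq'$ meets the quadrant where both edges are negative.

Suppose there is no reflex corner. If $p\in K$, add $\{p\}$ to $\omega$. Otherwise let $y$ run counterclockwise along $\partial K$. Let $q$ be the apex of the current side, sliding to the next apex along a segment at each corner. For $o$ interior to $K$, the vector $q-y$ never points along $y-o$, so it turns once. The vector $y-p$ has total turn zero. Hence at some moment $q-y$ passes $y-p$ counterclockwise.

If this happens on a side, its edge crosses $pq$. If it happens at a corner, $pqq'$ contains the corner. Either way we obtain a rainbow Tverberg partition. It determines $\omega$, except that two apices of the same colour could be exchanged; but that would reverse the direction of passage.

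It remains to show that reflex corners have probability $o(\pi)$, or zero if $\pi=0$. At a reflex corner, let $s$ be the end of $e$ on the positive side of $e'$, and define $s'$ symmetrically. The two partners of $s$ are on the negative side of $e'$, and likewise for $s'$. In each possible case below we produce $\Omega(k)$ samples with empty $K$. This settles the case $\pi=0$. Otherwise we may assume $\omega$ regular, and we bound how often a sample is produced.

*(a) The edges are $ab,b'c'$, and $s=a$, $s'=c'$.* The apices form an edge $ca'$ whose positive side misses the positive quadrant. Using any third triangle, form a sample containing $ab,b'c',ca'$. These edges are relevant, so each sample is produced $O(N^3)$ times.

In all other cases, $s$ has the colour of an end of $e'$, and $s'$ that of an end of $e$.

*(b) One edge, say $e'$, is negative at $x_0$.* By Lemma 1(3), all but $\delta k$ points of the colour of $s$ are on its negative side. Exchange $s$ with one of them. Each sample is produced $O(N^2\delta k)$ times.

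*(c) Both are positive at $x_0$ and have the same type.* Each has at most $\delta k$ points of the third colour on its negative side. Exchange $q$ and $q'$, which reverses the triangle of $e'$. Then exchange $q'$ with any further point of its colour. Each sample is produced $O(N^2\delta k)$ times.

*(d) Both are positive at $x_0$, the edges are $ab,b'c'$, and $s=b$, $s'=b'$.* The line through $x_0$ and the corner separates $\{a,b',c\}$ from $\{a',b,c'\}$. This is impossible, since the colouring is ordered at $x_0$.

The probability is therefore $O(N^3/k+N^2\delta)\pi+O(k^{-10})$. ∎

We may thus assume $\nu\le2\delta$, and it suffices to prove $\nu\ge(2-o(1))\pi$.

**Typical samples.** Fix a set $W$ of at most three edges. Choose a random sample $\omega$ and a random triangle $t_At_Bt_C$ of it, and write $K=K(\omega)$. Let $\omega_i$ be obtained by replacing $t_i$ with $p$, which then counts as having colour $i$. With probability $1-O(N^2\delta)$, the choice is *typical* in the following sense.

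- (T1) $\omega$ is regular, $x_0\in K$, and $K$ meets $pt_C$.
- (T2) Consider the $t_i$, the apices of the relevant edges of $\omega$, and the partners of the ends of $W$. These points span no relevant edge and include no end of $W$.
- (T3) No edge $ab$ of $\omega$ has both $at_B$ and $t_Ab$ relevant.
- (T4) The colourings of $\omega,\omega_A,\omega_B$ are ordered throughout $K,K(\omega_A),K(\omega_B)$ respectively, apart from the coloured points themselves.

Here (T1) follows from Proposition 3, and (T2) and (T3) are first-moment estimates. For (T2), note that $Nk$ edges span at most $(Nk)^{3/2}$ triangles.

For (T4), suppose the order fails at a point $y$ common to all triangles. Then it fails for two triangles. Otherwise a clockwise triple $a_1,b_2,c_3$ from three triangles would force the order $b_2,c_2,a_1,b_3,c_3,a_2$, which is wrong for the last two. The six points of two such triangles split into two consecutive rainbow triples, each in an open halfplane at $y$. Regrouping them gives a sample with empty $K$, and each such sample arises $O(N^2)$ times. As $K,K(\omega_A),K(\omega_B)$ are empty with probability $O(\delta)$, (T4) follows.

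Fix a typical choice. Let $x$ be the point of $K\cap pt_C$ nearest to $p$. If $x\ne p$, it lies on an edge $ab$ of $\omega$, of type $C$ by (T4) and Lemma 1(4). We define *legs* starting at $x$.

- The $C$-leg is $xt_C$.
- If $x=p$, the $A$-leg is $xt_A$ and the $B$-leg is $xt_B$.
- If $x\ne p$, the $B$-leg is $xb$ provided $at_B$ is relevant, and the $A$-leg is $xa$ provided $t_Ab$ is relevant. By (T3), at most one of these exists.

If $x\ne p$ and $t_Ab$ is irrelevant, let $\omega_A'$ be obtained from $\omega_A$ by replacing the apex of $ab$ with $t_A$. Define $\omega_B'$ symmetrically. Each $\omega_i$ or $\omega_i'$ omits one point of $X$, whose colour is its *surplus*.

**Walks.** A walk starts at a point of $K$ where some $e\in W$, of type $j$, is negative. It uses one of the above partitions, with surplus $i\ne j$, whose triangles contain its initial part. It follows a *guide*, which is either a side with apex of colour $l$ or an edge of $W$ of type $l$. It moves towards the end of the guide of colour $j$, its *target*. It stops on meeting $e$, on leaving a triangle that has no end of $e$ as a vertex, or at the target. By regularity it stays in $Z$. The walks used below have three properties.

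*No triangle is left through a side with apex of colour $j$.* This is Lemma 1(4), applied at the start, except for two triangles. For the triangle of $p$ in $\omega_C$, the walk starts on one of its sides $pt_j,pt_l$, and the order of $X\setminus\{p\}$ shows that it does not leave through $pt_l$. In the modified triangle of $\omega_i'$, the walk heads for the irrelevant side.

*A walk using some $\omega_i$ stays in $K$.* The triangle of an end of $e$ cannot be left, by Lemma 1(1) and (T2). Neither can the triangle of an end of a guide from $W$.

*The stopping point is the common point of Tverberg partitions.* By Lemma 1(3), until $e$ is met it can be completed by a partner of one of its ends, of either colour $i$ or $l$. If the walk meets $e$, take the guide and $e$ as segments. If it meets a side with apex of colour $i'\in\{i,l\}$, take this side and the guide as segments, and complete $e$ by $i'$. The same works where the walk crosses another edge of $W$, of type $i'$. If it reaches the target, take the target as a singleton, and complete $e$ by $i$.

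Keep all triangles not yet broken. The remaining points are balanced, and by (T2) every grouping of them into rainbow triangles works. If the target is reached along a guide from $W$, only the target's own triangle is broken, and the guide is not used.

A *solution for $W$* is a non-rainbow outcome of this kind, before the final grouping, in which each edge of $W$ is a segment or is completed. We also allow the singleton $p$ together with three completed edges.

An edge $e$ of type $j$ that is negative at $x$ is *cleared* if the $j$-leg exists and the walk along it meets $e$, at a point $y_e$. This walk uses $\omega_A$ on $xb$, $\omega_B$ on $xa$, and any $\omega_i$ with $i\ne j$ on $xt_j$.

Call two cleared edges $e,f$ of different types *opposed* if $f$ is negative at $y_e$ and $e$ is negative at $y_f$. There is then a walk from $y_e$ along $e$, and one from $y_f$ along $f$. Both use $\omega_i$ for the third colour $i$.

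We say that the following sets *fail*:

- (F1) $\{e\}$, if $e$ is negative at $x$ and not cleared;
- (F2) $\{e,f\}$, if $e$ is cleared, and $f$ is positive at $x$ and negative at $y_e$;
- (F3) $\{e,f\}$, if they are opposed and one of the two walks does not meet the other edge;
- (F4) $\{e,f,g\}$, if $e,f$ are opposed, both walks reach $e\cap f$, and $g$ is negative there but positive at $x,y_e,y_f$;
- (F5) three cleared edges of different types.

Say that $W$ *blocks* $K$ if at every point of $K$ some edge of $W$ is negative.

**Lemma 9.** *If $W$ blocks $K$, a subset of $W$ fails. A failing set is a matching. If $W$ fails and no proper subset has a solution, then $W$ has a solution; it has two if it also blocks $K$.*

*Proof.* Suppose no subset fails. If no edge is negative at $x$, then $W$ does not block $K$. If the negative edges have one type, take the last of the points $y_e$.

Otherwise they have two types. Let $e$ be alone in its type, and let $f$ be the edge of the other type cleared last. If neither $y_e$ nor $y_f$ is free of negative edges, then $e$ is opposed to each edge negative at $y_e$. The walk along $e$ meets all these edges. By Lemma 1(2) and (F4), no edge is negative at the last meeting point. This proves the first statement.

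We now produce the solutions. In each case, any two edges of $W$ have different types and are both non-positive at a point of $K$. So $W$ is a matching by Lemma 1(1).

*(F1) without a leg.* Say $e$ has type $B$, so $at_B$ is irrelevant. The walk from $x$ towards $p$ using $\omega_B'$ gives a solution, since the triangle $abt_B$ is not rainbow. The walk from $x$ towards $b$ using $\omega_A$ gives another, unless it meets $e$ inside $K$.

*(F1) with a leg, and (F2).* The target of the leg is not in $Z$. So, with $e$ still negative, the walk along the leg meets a side $g$, or the edge $g=f$. This gives one solution.

Let $l\ne j$ be the type of $g$. By the cyclic order, the end of $g$ of colour $j$ lies on the side of the leg where its triangle has apex of colour $l$. Walk on along $g$ towards that end, using the partition containing that triangle. For a leg $xt_j$ this is some $\omega_i$; for the leg $xb$ it is $\omega_A$ or $\omega_A'$. This gives a second solution, unless the walk meets $e$ inside $K$. In that case $W$ does not block $K$.

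*(F3).* A walk that does not meet the other edge gives a solution. If $W$ blocks $K$, this applies to both walks.

*(F4).* Both walks cross $g$, whose type is the third colour by Lemma 1(2). Each crossing gives a solution.

*(F5).* Here $x=p$. There are two ways to complete the three edges by three different colours. ∎

*Proof of Proposition 4.* Consider the non-rainbow Tverberg partitions with at most three non-rainbow parts. In each, *mark* the edges that are parts, and the edges inside non-rainbow parts that are negative at the common point. At most eight edges are marked. Let $G(W)$ be $k^{|W|}$ times the weight of the partitions in which all edges of $W$ are marked.

We claim that
$$G(W)\ge\mathbb E[\text{number of solutions for }W;\ \text{typical}].\tag3$$
Perform the final grouping uniformly at random, and fix a resulting partition. Its segments, singleton, non-rainbow parts and the part of $p$ determine which of their points were partners in $\omega$. The grouping formed $g=|W|+1$ triangles, or $g=|W|$ in case (F5). There are at most $\binom kg$ choices of these triangles and $g!^3$ ways of putting their points back. The grouping has probability $g!^{-2}$. Except in case (F5), the triangle $t_At_Bt_C$ is determined, which gives a factor $1/k$. So the partition has probability at most $k^{|W|}/k!^2$, proving (3).

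Put $(\rho_0,\rho_1,\rho_2,\rho_3)=(N^{-27},N^{-9},N^{-3},N^{-1})$. Then $G(\emptyset)\le\rho_0$, and atypical choices have probability $O(\rho_0)$. A *witness* is an inclusion-minimal matching $W$ with $1\le|W|\le3$ and $G(W)\ge\rho_{|W|}$.

By (3) and Lemma 9, a set $W$ containing no witness fails with probability $O(\rho_{|W|})$. So if three edges contain no witness, there is a typical choice for which no subset fails, and their closed positive sides meet. By Helly's theorem, every sample with empty $K$ contains a witness.

Fix a witness $W$ of size $s$. For $U\subsetneq W$, summing over the witnesses $W'\supset U$ gives
$$\sum_{W'}k^{|U|-|W'|}=O\big(G(U)/\rho_{|U|+1}\big)=O(\rho_s^2).$$
So $W$ together with the edges of a random sample contains another witness with probability $O(\rho_s^2)$. The same holds for a sample conditioned to contain $W$.

Let $\beta(W)$ be the probability that $W$ blocks $K$. Define $G'(W)$ like $G(W)$, but counting only partitions whose marked edges contain no other witness. Lemma 9 and the proof of (3) give
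$$G'(W)\ge2\beta(W)-O(\rho_s^2).\tag4$$

Next, a random sample containing $W$ has empty $K$ with probability at most $\beta(W)+O(\rho_s^2)$. To see this, generate it from $\omega$ by exchanging the ends of each edge of $W$ with two vertices of a further random triangle. The new edges are $W$, two *companions* joining each edge of $W$ to its new apex, and some others. With probability $1-O(\rho_0)$, the companions are positive at $x_0$ and the other new edges are irrelevant.

Assume this, that $\omega$ is typical, that $W$ does not block $K$, and that $W$ is the only witness of the new sample. By Lemma 1(2), at a point of $K$ on the line of an edge of $W$, its companions are not negative.

- If $s=1$, no edge of the new sample is negative at such a point. If there is no such point, the same holds at $x_0$.
- If $s\ge2$, any three edges of the new sample whose closed positive sides do not meet must include $W$. So we need only exclude $W=\{e,f\}$ together with a companion of $f$.

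In the last situation, let $K_e$ be the part of $K$ where $e$ is not negative. If $K_e$ meets the line of $f$, we are done. Otherwise $f$ is positive on $K_e$. If $K_e=K$, use $x_0$. If not, $K$ meets the line of $e$. The triangle of $f$ is counterclockwise, since $f$ is positive at $x_0$ or its line meets $K$. By Lemma 1(2) it has a vertex on the positive side of $e$, and none of the three edges is negative there.

Summing over the witnesses and using (4), we obtain
$$\pi\le(1+o(1))\sum_Wk^{-|W|}\Big(\tfrac12G'(W)+O(\rho_{|W|})\,G(W)\Big)\le\Big(\tfrac12+o(1)\Big)\nu .$$
By Lemma 8, the Tverberg partitions have weight at least $1-(1+o(1))\pi+\nu\ge1$. ∎
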